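\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newtheorem*{maintheorem}{Theorem \ref{main}}

\newcommand{\baire}{\omega^\omega}
\newcommand{\tree}{\omega^{<\omega}}
\newcommand{\rs}{{\upharpoonright}}
\newcommand{\cat}{{}^\frown}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\suc}{\mathrm{succ}}
\newcommand{\Lim}{\mathrm{Lim}}
\newcommand{\covM}{\mathrm{cov}(\mathcal{M})}

\title{Michael spaces need not exist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, consistently, the product of every Lindel\"of space with the Baire space is Lindel\"of. Hence the existence of a Michael space is independent of ZFC. In the opposite direction, we show that a selective ultrafilter yields a Michael space with no assumption on cardinal invariants.
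\end{abstract}

\maketitle

A Lindel\"of space $X$ is a \emph{Michael space} if $X\times\baire$ is not Lindel\"of. The first example was obtained from CH by E. Michael \cite{Michael} in 1963, and the question whether ZFC provides one is known as Michael's problem (see \cite[Problem 3.2]{Tall}). Examples exist under $\mathfrak b=\aleph_1$ (see L. B. Lawrence \cite{Lawrence}), under MA (K. Alster \cite{Alster}) and under $\mathfrak d=\covM$ (J. Moore \cite{Moore}). Moore also translated the problem into combinatorics by means of his Michael sequences, which we will handle through their rank functions:

\begin{definition}
Let $\theta$ be an uncountable regular cardinal. A function $r:\baire\to\theta$ is a \emph{Michael rank} if
\begin{itemize}
\item the range of $r$ is unbounded in $\theta$,
\item whenever $K\subseteq\baire$ is compact, $\delta\le\theta$ has uncountable cofinality and $r[K]\subseteq\delta$, then $\sup r[K]<\delta$.
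\end{itemize}
It is \emph{monotone} if $f\le^*g$ implies $r(f)\le r(g)$.
\end{definition}

More recently, A. Mart\'inez-Celis \cite{MC} studied the ranks that come from an ultrapower of $\omega$. He proved that a selective ultrafilter is what he calls a Michael ultrafilter exactly when the cofinality of its ultrapower is at most its coinitiality. It follows that there is a Michael space if there is a selective ultrafilter and $\max\{\mathfrak b,\mathfrak g\}=\mathfrak d$. He also showed that there are no Michael ultrafilters under $\mathfrak u<\mathfrak g$, although the Miller model, where this inequality holds, does have a Michael space.

We will show that the selective ultrafilter is enough by itself (Theorem \ref{selective}). Our main theorem says that some hypothesis beyond ZFC is unavoidable.

\begin{maintheorem}
If ZFC is consistent, then so is ZFC together with the statement that $X\times\baire$ is Lindel\"of for every Lindel\"of space $X$.
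\end{maintheorem}

No separation axiom is assumed of $X$. Together with Michael's example, this shows that Michael's problem is independent of ZFC.

There are three sections. The first relates Michael ranks to Michael spaces and obtains a rank from a selective ultrafilter. The second introduces two tree forcings and proves that they are proper and have the Laver property. In the third we divide the possible ranks into two classes, show that each class is destroyed by one of the two forcings, and build the model.

For cardinal invariants and forcing we refer to \cite{BJ}. We write $f\le g$ for pointwise domination and $f\le^*g$ for eventual domination. Filters contain the cofinite sets, and $f\le_\FF g$ means $\{n:f(n)\le g(n)\}\in\FF$. If $t$ is a node of a tree $T$, then $\suc_T(t)=\{z:t\cat z\in T\}$, $T_t$ is the set of nodes comparable with $t$, and $[T]$ is the set of branches. Given $d\in\baire$, an infinite $B\subseteq\omega$ is \emph{$d$-sparse} if $d(i)<k$ whenever $i<k$ are consecutive elements of $B$. A model $W\supseteq N$ has the \emph{Laver property} over $N$ if, for every sequence of finite sets $\langle H_m:m\in\omega\rangle\in N$ and every $f\in W\cap\prod_mH_m$, there is $S\in N$ with $f(m)\in S(m)$ and $|S(m)|\le2^m$ for all $m$.

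\section{Michael ranks}

Both parts of the first proposition go back to Moore \cite{Moore}. We prove them in the form in which they will be used.

\begin{proposition}\label{ranks}
\begin{enumerate}
\item If there is a Michael rank, then there is a Tychonoff Michael space.
\item If $\mathfrak b=\mathfrak c=\aleph_2$ and there is a Michael space, then there is a monotone Michael rank $r:\baire\to\omega_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Identify $\baire$ with $[\omega]^\omega\subseteq\mathcal P(\omega)$, put $r(c)=\theta$ for finite $c$, and let
\[X=\{(\alpha,c)\in(\theta+1)\times\mathcal P(\omega):\alpha\le r(c)\}.\]
The points $((\alpha,c),c)$ form a closed subset of $X\times[\omega]^\omega$ which maps continuously onto $\theta$, so this product is not Lindel\"of.

We check by induction on $\delta\le\theta$ that $X_\delta=\{(\alpha,c)\in X:\alpha\le\delta\}$ is Lindel\"of. Only the case of uncountable cofinality needs an argument. Given an open cover, cover the points $(\delta,c)\in X$ by countably many open boxes $(\beta_n,\delta]\times O_n$ whose traces on $X$ refine it. The compact set $K=\mathcal P(\omega)\setminus\bigcup_nO_n$ consists of infinite sets of rank below $\delta$. So some $\gamma<\delta$ bounds $r[K]$ and all the $\beta_n$, and the boxes cover $X_\delta\setminus X_\gamma$.

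(2) Let $X$ be Lindel\"of, and fix an open cover of $X\times\baire$ with no countable subcover. Recall that $X\times L$ is Lindel\"of for every $\sigma$-compact $L$. In particular there is a subcover of size at most $\mathfrak c$. Enumerate a subcover of least size $\theta\in\{\omega_1,\omega_2\}$, and let $U_\alpha$ be the union of its first $\alpha$ members. For each $\alpha<\theta$ there is $f_\alpha$ with $X\times\{f_\alpha\}\not\subseteq U_\alpha$. If $\theta=\omega_1<\mathfrak b$, all the $f_\alpha$ lie in one $\sigma$-compact set $L$, and $X\times L$ is contained in a single $U_\alpha$, which is absurd. So $\theta=\omega_2$.

For compact $K$, the set $K^*=\{g:\exists f\in K\ (g\le^*f)\}$ is $\sigma$-compact. Let $r(f)$ be the least $\alpha$ with $X\times\{f\}^*\subseteq U_\alpha$. This function is monotone and unbounded. If $r[K]\subseteq\delta$ and $\delta$ has uncountable cofinality, then the $U_\alpha$ with $\alpha<\delta$ cover the Lindel\"of space $X\times K^*$, so one of them does.
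\end{proof}

Call a filter \emph{selective} if it contains a pseudointersection of each of its countable subfamilies and, for each interval partition of $\omega$, a set meeting every interval at most once. The recursive choice in the next proof is the one used for selective ultrafilters in \cite[Section 2]{MC}. What removes the hypothesis on cardinal invariants is that we rank sets by how slowly they grow.

\begin{theorem}\label{selective}
If there is a selective filter, in particular if there is a selective ultrafilter, then there is a Michael space.
\end{theorem}

\begin{proof}
Let $\FF$ be selective and let $\mathcal S$ be the set of non-decreasing unbounded functions in $\baire$. Let $\theta$ be the least size of a subset of $\mathcal S$ with no $\le_\FF$-lower bound in $\mathcal S$. Then $\theta$ is uncountable, and by recursion there is a $\le_\FF$-decreasing sequence $\langle\eta_\alpha:\alpha<\theta\rangle$ in $\mathcal S$ with no lower bound. By minimality, $\theta$ is regular. For $X\in[\omega]^\omega$ let $\nu_X(n)=|X\cap n|$, and let $r(X)$ be the least $\alpha$ with $\nu_X\not\le_\FF\eta_\alpha$. Clearly $r$ is unbounded. It is bounded on each nonempty compact $K\subseteq[\omega]^\omega$, because $\min_{X\in K}\nu_X\in\mathcal S$.

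Suppose that $\delta<\theta$ has uncountable cofinality and that $r[K]$ is a cofinal subset of $\delta$. After removing from $K$ the countably many basic open sets on which $r$ is bounded below $\delta$, we may assume that $r$ is cofinal in $\delta$ on every nonempty open subset of $K$. Define
\[\mu_j(n)=\max_{X\in K}\ \min\{\nu_Y(n):Y\in K,\ Y\cap j=X\cap j\}.\]
Then $\mu_j\le\mu_{j+1}$, and $\mu_j\le_\FF\eta_\alpha$ for all $j$ and all $\alpha<\delta$. Taking a pseudointersection, we find $d_\alpha\in\mathcal S$ such that $\{n:\mu_{d_\alpha(n)}(n)\le\eta_\alpha(n)\}\in\FF$. As $\delta<\theta$, the $d_\alpha$ have a $\le_\FF$-lower bound $d\in\mathcal S$.

Choose $0=c_0<c_1<\cdots$ with $d(c_{k+1})\ge c_k$. The intersection of two selectors gives a set $A=\{a_0<a_1<\cdots\}\in\FF$ meeting each $[c_k,c_{k+2})$ at most once, so $a_i\le d(a_{i+1})$. Pick $X_i\in K$ recursively, with $X_{i+1}\cap a_i=X_i\cap a_i$ and $\nu_{X_{i+1}}(a_{i+1})\le\mu_{a_i}(a_{i+1})$. Their limit $X\in K$ satisfies $\nu_X(n)\le\mu_{d(n)}(n)$ for $n\in A\setminus\{a_0\}$. Hence $\nu_X\le_\FF\eta_\alpha$ for all $\alpha<\delta$, that is, $r(X)\ge\delta$. This contradiction shows that $r$ is a Michael rank.
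\end{proof}

The proof uses both halves of selectivity, which suggests the following.

\begin{question}
Does the existence of a q-point imply the existence of a Michael space?
\end{question}

\section{Two forcings with the Laver property}

Our conditions will be trees whose successor sets are large in a sense measured by Laver forcing. Related uses of ideals on countable sets can be found in \cite{HZ}, \cite{SZ} and \cite{GNR}. We begin with what we need about Laver forcing $\LL$ itself (see \cite{Laver} and \cite[Section 7.3]{BJ}). As usual, $T'\le_0T$ means that $T'\subseteq T$ is a Laver tree with the same stem.

\begin{itemize}
\item[(L1)] Suppose that for each $t\in T$ extending the stem we have a name $\dot a_t$ for which $T_t$ allows only finitely many values. Then there is $T'\le_0T$ such that $T'_t$ decides $\dot a_t$ for all such $t\in T'$.
\item[(L2)] If $N$ is a countable transitive model of enough of ZFC and $T\in\LL\cap N$, then there is $T'\le_0T$ all of whose branches, in any forcing extension, are Laver generic over $N$.
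\end{itemize}

The second fact is the usual fusion argument for properness. For each open dense $D\in N$, every tree of $N$ has a $\le_0$-extension $T'\in N$ in which each branch passes through a node $t$ with $T'_t\in D$. This is a statement about well-foundedness, so it is absolute.

Let $\LL_j$ be the $j$-step iteration of $\LL$, with generic reals $\dot y_{j-1},\dots,\dot y_0$ \emph{added in this order}. A condition of $\LL_j$ is \emph{stemless} if each of its coordinates is forced to have empty stem.

A \emph{width} is a non-decreasing unbounded function $\psi:\omega\to\omega\setminus\{0\}$. Given finite sets $H_m$, a \emph{$\psi$-slalom} is a sequence of sets $S(m)\subseteq H_m$ with $|S(m)|\le\psi(m)$. It \emph{catches} $f$ if $f(m)\in S(m)$ for all $m$. We write $\psi'$ for the width $\lfloor\sqrt\psi\rfloor$. The $\psi'$-slaloms are themselves the points of a product of finite sets. If a family of them is caught by a $\psi'$-slalom, then taking unions gives one $\psi$-slalom containing every member of the family coordinatewise. We call this \emph{merging}.

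\begin{lemma}\label{slaloms}
Let $\psi$ be a width.
\begin{enumerate}
\item Every sequence in $\prod_mH_m$ has a subsequence whose terms are all caught by one $\psi$-slalom.
\item If $p\in\LL_j$ is stemless and $\dot f$ names an element of $\prod_mH_m$, then there are a stemless $q\le p$ and a $\psi$-slalom $S$ such that $q$ forces that $S$ catches $\dot f$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a subsequence $f_1,f_2,\dots$ converging to some $f$ so fast that $f_i(m)=f(m)$ whenever $\psi(m)\le i$.

(2) Let $j=1$. Choose $n:p\to\omega$ with $n(\emptyset)=0$ and $|\{t:n(t)\le m\}|\le\psi'(m)$ for all $m$. By (L1) we may assume that $p_t$ forces $\dot f\rs n(t)\subseteq F(t)$, for some $F(t)\in\prod_mH_m$. By (1), shrink each successor set so that a $\psi'$-slalom $S_t$ catches all the $F(t\cat i)$. If $t$ is the last node of the generic branch with $n(t)\le m$, then $\dot f(m)\in S_t(m)$. So $S(m)=\bigcup\{S_t(m):n(t)\le m\}$ works.

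For $j>1$, apply this with width $\psi'$ to the last coordinate, apply the induction hypothesis with width $\psi'$ to the name of the resulting slalom, and merge.
\end{proof}

We can now describe the successor sets. Each of the forcings $\QQ_0$ and $\QQ_1$ has its own alphabets $\Sigma_k$, for $k\in\omega$, and its own notions of \emph{passive} and \emph{$j$-active} subsets of $\Sigma_k$, for $1\le j\le k$.

\begin{definition}
For $\QQ_0$, let $\Sigma_k$ be the set of tuples $z=(z_0,\dots,z_{k-1})$ of elements of $\tree$. For $Z\subseteq\Sigma_k$ let
\[\Lim_jZ=\{(y_0,\dots,y_{j-1})\in(\baire)^j:\forall m\ \exists z\in Z\ \forall i<j\ (y_i\rs m\subseteq z_i)\}.\]
The passive sets are the singletons. A set $Z$ is $j$-active if
\begin{itemize}
\item some stemless condition of $\LL_j$ forces $(\dot y_0,\dots,\dot y_{j-1})\in\Lim_jZ$, and
\item the set $\{z_i(n):z\in Z,\ n<|z_i|\}$ is finite whenever $j\le i<k$ and $n\in\omega$.
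\end{itemize}

For $\QQ_1$, let $\Sigma_k=\tree$. The passive sets are the infinite $\subseteq$-chains. A set $Z$ is $j$-active, for any $j$, if some stemless Laver tree forces that infinitely many initial segments of the generic real belong to $Z$.
\end{definition}

A set is \emph{active} if it is $j$-active for some $j$. Being passive and being $j$-active are the possible \emph{kinds} of a set. In the case of $\QQ_0$, a $j$-active set has $j$ free coordinates, and the remaining ones are bounded. The next lemma lets us bound one more coordinate while keeping the others free.

\begin{lemma}\label{fix}
In the case of $\QQ_0$, let $1\le j<k$ and let $Z\subseteq\Sigma_k$ be $(j+1)$-active. There are a stemless Laver tree $L$ and finite sets $Z(s)\subseteq Z$, for $s\in L$, such that
\begin{itemize}
\item $s\subseteq z_j$ for all $z\in Z(s)$,
\item $\bigcup_{c\in C}Z(y\rs c)$ is $j$-active for every $y\in[L]$ and every infinite $C\subseteq\omega$.
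\end{itemize}
\end{lemma}

\begin{proof}
Let $p\in\LL_{j+1}$ witness that $Z$ is $(j+1)$-active. Let $N$ be the transitive collapse of a countable elementary submodel of a large $H(\chi)$ containing $p$ and $Z$. Obtain $L$ by applying (L2) to $N$ and the first tree of $p$.

Fix $y\in[L]$. In $N[y]$, the rest of $p$ is a stemless condition $p'$ of $\LL_j$ which forces
\begin{equation}\label{inlim}
(\dot y_0,\dots,\dot y_{j-1},y)\in\Lim_{j+1}Z.
\end{equation}
Apply (L2) to $N[y]$ and the first tree of $p'$. Then, in the extension by $y_{j-1}$, apply it to $N[y][y_{j-1}]$ and the second tree of $p'$, and so on. This defines a stemless condition $q$ of the true $\LL_j$ forcing that the generic tuple is generic over $N[y]$ below $p'$. Since \eqref{inlim} is an arithmetical statement, $q$ forces it.

Enumerate the tuples $u\in(\tree)^j$. For $s\in L$ and each of the first $|s|$ tuples $u$, put into $Z(s)$ one $z\in Z$ with $s\subseteq z_j$ and $u_i\subseteq z_i$ for all $i<j$, if there is such a $z$. Let $Z'=\bigcup_{c\in C}Z(y\rs c)$. Any tuple satisfying \eqref{inlim} lies in $\Lim_jZ'$, since each of its restrictions is among the first $c$ tuples for all large $c\in C$. Moreover, for each $n$ we have $z_j(n)=y(n)$ for all but finitely many $z\in Z'$. The coordinates above $j$ were already bounded in $Z$. So $Z'$ is $j$-active.
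\end{proof}

The general theory of both forcings rests on two properties.

\begin{lemma}\label{kinds}
The following hold for $\QQ_0$ and for $\QQ_1$.
\begin{enumerate}
\item For $k\ge1$ the set $\Sigma_k$ is $k$-active. A $j$-active set contains a passive set, and it contains a $j'$-active set whenever $1\le j'\le j$. No subset of a passive set is active.
\item Let $Z$ be passive or $j$-active, let $F:Z\to\prod_mH_m$ and let $\psi$ be a width. There is $Z'\subseteq Z$ of the same kind such that one $\psi$-slalom catches every element of $F[Z']$. In particular, every finite colouring of $Z$ is constant on a subset of the same kind.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $\QQ_0$, use Lemma \ref{fix} repeatedly. For $\QQ_1$, an active set contains an infinite chain in a forcing extension, and hence in the ground model, by the absoluteness of well-foundedness. The other assertions are clear.

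(2) For passive sets this is trivial or follows from Lemma \ref{slaloms}(1). Let $Z$ be $j$-active, with witness $p$, and work in the extension. For $\QQ_0$, choose $z^m\in Z$ with $y_i\rs m\subseteq z^m_i$ for all $i<j$. For $\QQ_1$, let the $z^m$ enumerate the initial segments of the generic real that belong to $Z$. By Lemma \ref{slaloms}(1), some $\psi'$-slalom $\dot S$ catches $F(z^m)$ for infinitely many $m$. By Lemma \ref{slaloms}(2) and merging, a stemless $q\le p$ forces that $\dot S$ is contained in a ground model $\psi$-slalom $S$. Then $q$ witnesses that $Z'=\{z\in Z:S\text{ catches }F(z)\}$ is $j$-active. For the last assertion take $\psi(0)=1$.
\end{proof}

Let $\mathbb T=\bigcup_k\prod_{i<k}\Sigma_i$. Fix an injection $e:\mathbb T\to\omega$ with $e(\emptyset)=0$ and $e(t\cat z)>e(t)$. In the case of $\QQ_0$ we also require $e(t\cat z)\ge|z_i|$ for all $i$. For the rest of this section $\QQ$ is either of the two forcings.

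\begin{definition}
A condition of $\QQ$ is a tree $p\subseteq\mathbb T$ together with a nonempty node $s_p\in p$, its \emph{stem}, comparable with all nodes of $p$ and such that:
\begin{itemize}
\item for every $t\in p$ extending $s_p$, the set $\suc_p(t)$ is passive or active (we apply the same adjective to $t$),
\item every branch of $p$ passes through infinitely many active nodes,
\item if $t\subsetneq t'$ are active and there is no active node between them, then $\suc_p(t')$ is $|t|$-active.
\end{itemize}
We let $q\le p$ if $q\subseteq p$ and $s_q\supseteq s_p$. The extension is \emph{pure} if $s_q=s_p$.
\end{definition}

Only nodes extending the stem are called active or passive. An active node with no active node below it is a \emph{first} active node. Conditions exist by Lemma \ref{kinds}(1), and for the same reason a node that is active in $q\le p$ is active in $p$. If $t\in p$ extends $s_p$, then $p_t$ is a condition with stem $t$. Replacing successor sets by subsets of the same kind also gives a condition.

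A generic filter $G$ determines the branch $x=\bigcup_{q\in G}s_q$, which belongs to $[q]$ for all $q\in G$. For $q\in G$ put
\[B_q=\{k:x\rs k\text{ is an active node of }q\}.\]
This set is infinite, because the second clause of the definition is absolute.

\begin{lemma}\label{pure}
Let $p\in\QQ$.
\begin{enumerate}
\item If $1\le j\le|s_p|$, then $p$ has a pure extension whose first active nodes are all $j$-active.
\item If $\dot a$ names an element of a finite set, then a pure extension of $p$ decides $\dot a$.
\item If $D\subseteq\QQ$ is open dense, then $p$ has a pure extension $q$ with $q_t\in D$ for every first active node $t$ of $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Shrink the successor set of each first active node $t$ to a passive set. The next active nodes above $t$ are $|t|$-active and $|t|\ge j$, so their successor sets can be shrunk to $j$-active ones.

(2) and (3). In either case, let $E$ be the dense set of conditions with the desired property. Call a node $v\supseteq s_p$ of $p$ \emph{good} if $p_v$ has a pure extension in $E$, and \emph{bad} otherwise.

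Suppose that $Z\subseteq\suc_p(v)$ is passive and that $v\cat z$ is good for all $z\in Z$, with witness $q^z$. Then $\bigcup_{z\in Z}q^z$ is a condition with stem $v$. In case (3) it belongs to $E$. In case (2) it does so after shrinking $Z$ to a passive set on which the decided value is constant. Thus $v$ is good.

Now let $v$ be bad. By Lemma \ref{kinds}(2), $\suc_p(v)$ has a subset of the same kind that leads only to good nodes or only to bad nodes. This subset contains a passive set, so it leads to bad nodes. Hence, if $s_p$ were bad, there would be a pure extension of $p$ in which all nodes extending $s_p$ are bad. Such a condition has no extension in $E$, a contradiction.
\end{proof}

The properties in (2) and (3) persist under further pure extensions. The \emph{joints} of a condition are its stem and the immediate successors of its active nodes. The \emph{level} of a joint is the number of active nodes strictly below it.

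\begin{lemma}\label{fusion}
For each $m$ and each nonempty $u\in\mathbb T$, let $E_{m,u}$ be a set of conditions with stem $u$ which is closed under pure extensions and contains a pure extension of every condition with stem $u$. Then every $p$ has a pure extension $q$ such that $q_u\in E_{m,u}$ whenever $u$ is a joint of $q$ of level $m$.
\end{lemma}

\begin{proof}
Let $q^0=p$. To obtain $q^{m+1}$, replace $q^m_u$ by a pure extension in $E_{m,u}$, for each joint $u$ of level $m$. If $m>0$, use Lemma \ref{pure}(1) to make the first active nodes of this extension $(|u|-1)$-active, so that $q^{m+1}$ is a condition. From $q^m$ on, nothing changes below the joints of level $m$, and every branch passes through such a joint. Therefore $q=\bigcap_mq^m$ is a condition, and it is as required.
\end{proof}

\begin{proposition}\label{properties}
The forcing $\QQ$ is proper and has the Laver property. Moreover, for every $d\in\baire\cap V[G]$ there is $q\in G$ such that $B_q$ is $d$-sparse.
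\end{proposition}

\begin{proof}
Let $N$ be a countable elementary submodel containing $p$, and let $D_m$, $m\in\omega$, list the open dense sets in $N$. Run the proof of Lemma \ref{fusion} with $E_{m,u}$ given by Lemma \ref{pure}(3) for $D_m$, performing each step inside $N$. Then $D_m\cap N$ is predense below $q^{m+1}$, so $q$ is $N$-generic.

Given a name $\dot d$, apply Lemma \ref{pure}(3) at each joint $u$ to the open dense set of conditions $p'$ that force $\dot d(|u|-1)<|s_{p'}|$. The resulting fusion $q$ forces that $B_q$ is $\dot d$-sparse.

For the Laver property, let $\dot f$ name an element of $\prod_mH_m$. Put $n(s_p)=0$ and $n(u)=e(u)$ for the other nodes. By Lemmas \ref{pure}(2) and \ref{fusion}, there is a pure extension $q$ of $p$ such that, for each joint $u$, $q_u$ forces $\dot f\rs n(u)\subseteq F(u)$ for some $F(u)\in\prod_mH_m$.

Fix a joint $u$. The nodes from $u$ up to and including the first active nodes of $q_u$ form a well-founded tree $R_u$. We claim that for every $v\in R_u$ and every width $\psi$, the successor sets of the nodes of $R_u$ extending $v$ can be shrunk, keeping their kinds, so that one $\psi$-slalom catches $F(u')$ for all the remaining joints $u'\supseteq v$ of the next level. If $v$ is active, this is Lemma \ref{kinds}(2). If $v$ is passive, induction gives a $\psi'$-slalom for each successor of $v$; apply Lemma \ref{kinds}(2) to these slaloms and merge.

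Use the claim at every joint $u$, with $v=u$ and $\psi(m)=\lfloor2^m/(m+1)\rfloor$, and let $S_u$ be the slalom obtained. The trees $R_u$ are pairwise disjoint, so the shrinkings together produce a condition. This condition forces $\dot f(m)\in S_u(m)$, where $u$ is the last joint along $x$ with $n(u)\le m$. At most $m+1$ joints satisfy $n(u)\le m$, and so $\bigcup\{S_u(m):n(u)\le m\}$ has at most $2^m$ elements.
\end{proof}

\section{A model without Michael spaces}

The compact sets that destroy a rank have to keep working after new reals are added. A Laver real will guarantee this. From now on Laver reals are strictly increasing, that is, we force below the tree of strictly increasing sequences. The following lemma is a variation on A. Miller's proof \cite{Miller} that the Laver model has no q-points.

\begin{lemma}\label{freeze}
Let $N$ be a model of ZFC and let $\mathcal B\in N$ be a family of infinite subsets of $\omega$ that has a $d$-sparse member for every $d\in\baire\cap N$. Let $\ell$ be a Laver real over $N$, let $W$ have the Laver property over $N[\ell]$, and let $A\subseteq\omega$ belong to $W$.
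\begin{enumerate}
\item There is $B\in\mathcal B$ such that, for all but finitely many pairs $i<k$ of consecutive elements of $B$, if $k\in A$ then $A\cap[i,k)\ne\emptyset$.
\item If $A$ is infinite, then $A\setminus B$ is infinite for some $B\in\mathcal B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the Laver property, there is in $N[\ell]$ an array of sets $a_{c,j}\subseteq\ell(c)$, for $c\in\omega$ and $j<2^c$, such that each $A\cap\ell(c)$ is one of the $a_{c,j}$. We argue by density in $N$, below a Laver tree $T$ with nonempty stem. Throughout, $t$ is a node extending the stem, $u$ is an immediate successor of $t$, and $j<2^{|t|}$.

By (L1) we may assume that $T_u$ decides $\dot a_{|t|,j}$, with value $a_{u,j}$. After shrinking the successor sets, $a_{u,j}$ converges to a set $A_{t,j}$ as $u$ runs through the successors of $t$. Let $m_u$ be the largest $m\le\max u$ such that $a_{u,j}\cap m=A_{t,j}\cap m$ for all $j$. Then $m_u$ tends to infinity along the successors of $t$.

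Choose $d$ so that each infinite $A_{t,j}$ meets $[i,d(i))$ for all but finitely many $i$. For each $t$ there is then $n_t>\max t$ such that, for all $j$, $i$ and $k$,
\begin{equation}\label{gap}
k\ge n_t,\quad k\in A_{t,j},\quad d(i)<k\quad\Longrightarrow\quad A_{t,j}\cap[i,k)\ne\emptyset.
\end{equation}
Indeed, take $n_t$ above all the finite $A_{t,j}$, and so large that each infinite $A_{t,j}$ has an element below $n_t$ and above all its exceptional values of $i$.

Next choose $d'\ge d$ so that, for each $t$ and all but finitely many $i$, some successor $u$ of $t$ has $i<m_u$ and $n_u\le d'(i)$. Let $B\in\mathcal B$ be $d'$-sparse. Letting $i$ range over $B$, we see that every $t$ has infinitely many successors $u$ with $B\cap[m_u,n_u)=\emptyset$. Keeping only these successors gives a Laver tree $T'\le_0T$.

Assume $\ell\in[T']$. Let $i<k$ be consecutive in $B$, with $\ell(c-1)\le k<\ell(c)$ and $c$ larger than the length of the stem. Put $t=\ell\rs c$ and $u=\ell\rs(c+1)$. Since $m_t\le k<n_u$, and $k$ lies in neither $[m_t,n_t)$ nor $[m_u,n_u)$, we have $n_t\le k<m_u$. Therefore every $a_{c,j}$ agrees with $A_{t,j}$ up to and including $k$. By \eqref{gap}, if $a_{c,j}$ contains $k$ then it meets $[i,k)$. In particular this holds for $A\cap\ell(c)$.

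(2) Apply (1) to an $\ell$-sparse set $A'\subseteq A$. The function sending $a$ to the least element of $B$ above $a$ belongs to $N$, so it is eventually dominated by $\ell$. Hence, for large consecutive $i<k$ in $B$, the interval $[i,k]$ contains at most one point of $A'$. By (1), $A'\cap B$ is finite.
\end{proof}

For $\varepsilon\in\{0,1\}$, say that $W$ is an \emph{$\varepsilon$-extension} of $M$ if there are a $\QQ_\varepsilon$-generic filter $G$ over $M$ and a Laver real $\ell$ over $M[G]$ such that $W$ has the Laver property over $M[G][\ell]$. By Proposition \ref{properties}, Lemma \ref{freeze} then applies to $N=M[G]$ and $\mathcal B=\{B_q:q\in G\}$.

Ranks will be classified by their behaviour on functions that stay small along very long intervals. For $g\in\baire$ and $D:\tree\to\omega$, let
\[Y(g,D)=\{f\in\baire:\text{for infinitely many }c,\ f\le g\text{ on }[c,D(f\rs c))\}.\]
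The first forcing is meant for ranks that are unbounded on these sets. The idea of letting a function depend on the gaps of a set comes from the compact set $K_0$ of \cite{MC}.

\begin{proposition}\label{zero}
Let $W$ be a $0$-extension of $M$ and let $g\in\baire\cap M$. In $W$ there is a compact $K\subseteq\baire$ such that:
\begin{enumerate}
\item every element of $K$ is $\le^*$ some function in $M$,
\item if $R\in M$ is a subset of $\baire$ that meets $Y(g,D)$ for every $D\in M$, then some $f\in R$ is $\le^*$ an element of $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x$ be the generic branch. The intervals $I_k=[e(x\rs k),e(x\rs(k+1)))$ partition $\omega$. Write $x(k)=(\sigma_{k,0},\dots,\sigma_{k,k-1})$, and extend all finite sequences by zeros. For $A\subseteq\omega$ and $n\in I_k$ define
\[
f_A(n)=\begin{cases}\sigma_{k,i}(n)&\text{if }k\in A,\ A\cap k\ne\emptyset\text{ and }i=\max(A\cap k),\\0&\text{otherwise.}\end{cases}
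\]
The map $A\mapsto f_A$ is continuous, so $K=\{\max(g,f_A):A\subseteq\omega\}$, computed in $W$, is compact.

(1) For a condition $q$, let $g_q(n)$ be the maximum of the values $z_i(n)$, where $t\in q$, $e(t)\le n$, $z\in\suc_q(t)$, and one of the following holds:
\begin{itemize}
\item $t$ is passive and $i<|t|$,
\item $t$ is active, there is a nearest active node $t^-$ strictly below $t$, and $|t^-|\le i<|t|$.
\end{itemize}
Only finitely many $t$ are involved. Each contributes finitely many values, since its successor set is a singleton in the first case and $|t^-|$-active in the second. With $\max\emptyset=0$, this defines $g_q\in\baire\cap M$.

Given $A\in W$, take $q\in G$ such that $B_q$ is as in Lemma \ref{freeze}(1), and let $k$ be large. If $k\notin B_q$, then $x\rs k$ is passive in $q$. If $k\in B_q\cap A$, then $\max(A\cap k)\ge\max(B_q\cap k)$. In both cases $f_A\le g_q$ on $I_k$, and if $k\notin A$ then $f_A$ vanishes on $I_k$. Hence $f_A\le^*g_q$.

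(2) We work in $M$. Given $p\in\QQ_0$, it suffices to find $f\in R$ and $q\le p$ forcing $f\le^*\max(g,f_{B_q})$.

Number the active nodes along each branch of $p$ as $0,1,2,\dots$, and shrink the successor sets of the odd ones to singletons. Call an active node of the remaining tree \emph{marked} if its number is $2m+2$ for some $m$. For such a node $t$, let $j(t)$ be the length of the active node numbered $2m$ below $t$. The node numbered $2m+1$ has length at least $j(t)+1$, so by Lemma \ref{kinds}(1) the set $\suc_p(t)$ contains a $(j(t)+1)$-active set $Z_t$. Let $L_t$ and $Z_t(s)$, for $s\in L_t$, be given by Lemma \ref{fix}. For $z\in Z_t$, the remaining tree does not split between $t\cat z$ and the next marked node. We denote that node by $t^z$.

For $s\in\tree$, let $y_t(s)\in L_t$ be the node of length $|s|$ obtained by choosing, at each step $n$, the least available successor that is at least $s(n)$. Define
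\[D(s)=\max\{e(t^z):t\text{ is marked},\ e(t)\le|s|,\ z\in Z_t(y_t(s))\}.\]
This is the maximum of a finite set. Pick $f\in R\cap Y(g,D)$, and let $C$ be the infinite set of those $c$ for which $f\le g$ on $[c,D(f\rs c))$. For marked $t$, the union $y_t$ of the nodes $y_t(f\rs c)$ is a branch of $L_t$, and $y_t\ge f$. Replace the successor set of $t$ by
\[\bigcup\{Z_t(y_t\rs c):c\in C,\ c\ge e(t)\},\]
which is $j(t)$-active by Lemma \ref{fix}. The result is a condition $q\le p$ whose active nodes are the surviving even-numbered ones.

Assume $q\in G$ and let $t=x\rs k$ be marked. Then $z=x(k)$ belongs to $Z_t(y_t\rs c)$ for some $c\in C$ with $c\ge e(t)$. Also $k\in B_q$ and $\max(B_q\cap k)=j(t)$. Consider $n\in[e(t),e(t^z))$. If $n<c$, then $n<|z_{j(t)}|\le e(t\cat z)$, so $n\in I_k$ and
\[f_{B_q}(n)=z_{j(t)}(n)=y_t(n)\ge f(n).\]
If $n\ge c$, then $c\le n<e(t^z)\le D(f\rs c)$, so $f(n)\le g(n)$. As $t$ runs through the marked nodes along $x$, the intervals $[e(t),e(t^z))$ cover a cofinite set. This proves (2).
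\end{proof}

The second forcing handles the remaining ranks.

\begin{proposition}\label{one}
Let $W$ be a $1$-extension of $M$ in which $|\baire\cap M|<\mathfrak b$, and let $\langle D_g:g\in\baire\cap M\rangle\in M$ be a family of functions from $\tree$ to $\omega$. In $W$ there are compact sets $K_j$ such that
\[\baire\cap M\subseteq\bigcup_{j\in\omega}K_j\subseteq\bigcup_{g\in\baire\cap M}Y(g,D_g).\]
\end{proposition}

\begin{proof}
Let $x$ be the generic branch. Say that $f$ is \emph{under} $z\in\tree$ if $f(n)\le z(n)$ for all $n<|z|$, and put $A_f=\{k:f\text{ is under }x(k)\}$.

We first check that $A_f$ is infinite for $f\in M$. If a stemless tree witnesses that $Z$ is active, then so does its subtree of nodes that $f$ is under. Hence $f$ is under some member of $Z$. Every condition has arbitrarily long active nodes, so genericity applies.

Since $|\baire\cap M|<\mathfrak b$, there is $h\in W$ such that every $f\in\baire\cap M$ satisfies $f\le^*h$ and $A_f\cap[m,h(m))\ne\emptyset$ for all large $m$. The sets
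\[K_j=\{f:f\le h+j\text{ and }A_f\cap[m,h(m))\ne\emptyset\text{ for all }m\ge j\}\]
are compact and cover $\baire\cap M$. It remains to show that each $f\in W$ with $A_f$ infinite belongs to some $Y(g,D_g)$.

Let $p\in\QQ_1$, and work in $M$. For passive $t$, the union of $\suc_p(t)$ is a function $y_t\in\baire$. Take $g$ with $y_t\le^*g$ for all such $t$, and $c_t\ge|t|$ such that $y_t\le g$ on $[c_t,\infty)$. Only finitely many $s\in\omega^{c_t}$ are pointwise below $y_t$. So, by removing finitely many successors of each passive $t$, we may arrange that every remaining successor $z$ has $|z|\ge c_t$ and $|z|\ge D_g(s)$ for all these $s$. The new condition has the following property:
\begin{itemize}
\item[$(*)$] if $t$ is passive and $f$ is any function under a successor of $t$, then $f\le g$ on $[c_t,D_g(f\rs c_t))$.
\end{itemize}
Thus the conditions satisfying $(*)$ for some $g\in M$ and some numbers $c_t\ge|t|$ are dense.

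Now let $A_f$ be infinite. By Lemma \ref{freeze}(2), there is $q\in G$ such that $A_f\setminus B_q$ is infinite. Choose $q'\le q$ in $G$ satisfying $(*)$. For all large $k\in A_f\setminus B_q$, the node $x\rs k$ is passive in $q$, and hence in $q'$. By $(*)$ we get $f\in Y(g,D_g)$.
\end{proof}

We are ready for the main theorem.

\begin{theorem}\label{main}
If ZFC is consistent, then so is ZFC together with the statement that $X\times\baire$ is Lindel\"of for every Lindel\"of space $X$.
\end{theorem}

\begin{proof}
Assume GCH, and let $S_0,S_1$ be disjoint stationary subsets of $\{\delta<\omega_2:\mathrm{cf}(\delta)=\omega_1\}$. Consider the countable support iteration of length $\omega_2$ that uses $\QQ_0$ at the stages in $S_0$, $\QQ_1$ at the stages in $S_1$, and Laver forcing at all other stages. Let $V_\alpha$ be the model after $\alpha$ stages, and let $W=V_{\omega_2}$.

The iterands are proper, have size $\mathfrak c$ and have the Laver property. We use the following standard facts about such iterations (see \cite{BJ} and \cite{Shelah}).
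\begin{itemize}
\item The iteration is proper and $\aleph_2$-c.c., so $S_0$ and $S_1$ remain stationary. CH holds in $V_\alpha$ for $\alpha<\omega_2$, and no real first appears at a stage of uncountable cofinality. Since dominating reals are added cofinally often, $\mathfrak b=\mathfrak c=\aleph_2$ in $W$.
\item Countable support iterations of proper forcings preserve the Laver property, so $W$ has it over every $V_\alpha$. Consequently, $W$ is an $\varepsilon$-extension of $V_\delta$ for every $\delta\in S_\varepsilon$.
\item Given in $W$ a structure on $\baire\cup\omega_2$ in a countable language, there is a club of $\delta<\omega_2$ such that, if $\mathrm{cf}(\delta)=\omega_1$, its restriction to $(\baire\cap V_\delta)\cup\delta$ is an elementary substructure and belongs to $V_\delta$. This is the usual reflection argument, as in \cite{BS}.
\end{itemize}

Suppose that $W$ contains a Michael space. By Proposition \ref{ranks}(2), it contains a monotone Michael rank $r:\baire\to\omega_2$. We code functions $D:\tree\to\omega$ by reals and distinguish two cases.

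\smallskip
\emph{Case 0: there is $g$ such that $r$ is unbounded on $Y(g,D)$ for every $D$.} By reflection, choose $\delta\in S_0$ so that $M=V_\delta$ contains $g$ and $r\rs M$, we have $r(f)<\delta$ for all $f\in\baire\cap M$, and for each $\alpha<\delta$ the set
\[R_\alpha=\{f\in\baire\cap M:r(f)\ge\alpha\}\in M\]
meets $Y(g,D)$ for every $D\in M$. Let $K$ be the compact set of Proposition \ref{zero}. By its first property and monotonicity, $r[K]\subseteq\delta$. By its second property, applied to each $R_\alpha$, we have $\sup r[K]=\delta$. As $\mathrm{cf}(\delta)=\omega_1$, this contradicts the definition of a Michael rank.

\smallskip
\emph{Case 1: for every $g$ there are $D_g$ and $\alpha_g<\omega_2$ with $r[Y(g,D_g)]\subseteq\alpha_g$.} By reflection, choose $\delta\in S_1$ so that $M=V_\delta$ contains the family $\langle D_g:g\in\baire\cap M\rangle$, we have $\alpha_g<\delta$ for all $g\in\baire\cap M$, and $r[\baire\cap M]$ is cofinal in $\delta$. Let the sets $K_j$ be given by Proposition \ref{one}. Then $r[K_j]\subseteq\delta$, so $\sup r[K_j]<\delta$ for each $j$. Since $\mathrm{cf}(\delta)=\omega_1$ and the $K_j$ cover $\baire\cap M$, the set $r[\baire\cap M]$ is bounded below $\delta$, a contradiction.
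\end{proof}

A space is \emph{productively Lindel\"of} if its product with every Lindel\"of space is Lindel\"of. This property passes to continuous images, which gives the following.

\begin{corollary}
It is consistent that every analytic metrizable space is productively Lindel\"of. In particular, it is consistent that some productively Lindel\"of metrizable space, namely $\baire$, is neither $\sigma$-compact nor Menger.
\end{corollary}

Thus Problems 3.4, 3.7 and 3.8 of \cite{Tall} consistently have negative answers. D. Repov\v s and L. Zdomskyy \cite{RZ} proved that all productively Lindel\"of spaces are Menger if there is a Michael space, so that statement is also independent of ZFC.

We close with the cardinal invariants of our model. By the results recalled at the beginning, any model without Michael spaces satisfies $\aleph_1<\mathfrak b$ and $\covM<\mathfrak d$, and by Theorem \ref{selective} it has no selective filter. When $\mathfrak c\le\aleph_2$, the only possibility is $\covM=\aleph_1$ and $\mathfrak b=\mathfrak d=\aleph_2$, and these are the values in $W$. Countable support iterations do not reach a larger continuum, so the following remains open.

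\begin{question}
Is it consistent that there is no Michael space and $\mathfrak c>\aleph_2$? Is it consistent that there is none and $\mathfrak b<\mathfrak d$?
\end{question}

\end{document}
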